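# Confinement at every bare coupling for non-abelian Yang–Mills theory on anisotropic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Wilson's lattice gauge theory with gauge group $\mathrm{SU}(N)$, $\mathrm U(N)$ or $\mathrm{Sp}(N/2)$, $N\ge2$, in any dimension $d\ge 3$. The lattice spacing in two directions is $\xi$ times smaller than in the others. We prove that for every value of the bare coupling, however weak, the area law holds once $\xi$ is large enough. It holds for all loops and all infinite-volume Gibbs measures. When $d=3$, every plaquette coupling may be arbitrarily large.

The proof bounds a Wilson loop expectation by the probability that the loop is spanned by a surface in a plaquette percolation. Its analytic input is that a two-dimensional non-abelian sigma model, at any temperature and with any boundary condition, is insensitive to slowly varying external gauge fields. The isotropic case $\xi=1$ remains open.

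## 1 Introduction

### 1.1 Overview

Euclidean Yang–Mills theory formally gives a connection with curvature $F$ the weight $\exp(-\frac1{2g^2}\int|F|^2)$, where $g$ is the bare coupling. Wilson's lattice theory [Wi] replaces the connection by matrices on edges. If the spacing in direction $\mu$ is $a_\mu$, a Riemann sum gives the plaquettes in the $\mu\nu$-plane a coefficient proportional to $a_1\cdots a_d/(g^2a_\mu^2a_\nu^2)$. In this paper $a_1=a_2$ is smaller than $a_3=\dots=a_d$.

Let $G\subset \mathrm U(N)$ be compact and connected. We assume that its commutator subgroup $H$ is simply connected and contains a scalar matrix $z\neq1$. This holds for $\mathrm{SU}(N)$, $\mathrm U(N)$ and $\mathrm{Sp}(N/2)$ when $N\ge2$. Let $Z$ be the group generated by $z$, and let $n$ be its order.

Call directions $1,2$ of $\mathbb Z^d$ *longitudinal* and the others *transverse*. A plaquette is *longitudinal*, *mixed* or *transverse* according as two, one or none of its directions are longitudinal. Its coupling $\beta_p$ is then $\beta_\parallel$, $\beta_{\rm m}$ or $\beta_\perp$. A configuration assigns $Q_e\in G$ to each directed edge, with $Q_{e^{-1}}=Q_e^{-1}$. The action is
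$$\sum_p\beta_p\operatorname{Re}\operatorname{tr}Q_p . \tag{1.1}$$
Here $\operatorname{tr}$ is the normalized trace, $Q_p$ is the product around $p$, and each unoriented plaquette is counted once.

A *Gibbs measure* is a law whose conditional densities on finite sets of edges, relative to Haar measure, are proportional to the exponential of the action. Every infinite-volume limit, under any boundary conditions, is a Gibbs measure. With $\xi=a_3/a_1$, the Riemann sum gives
$$(\beta_\parallel,\beta_{\rm m},\beta_\perp)=(\beta\xi^2,\ \beta,\ \beta\xi^{-2}), \tag{1.2}$$
where $\beta\propto a_3^{d-4}/g^2$ is the dimensionless inverse bare coupling.

For a loop $\ell$ of length $|\ell|$, put $W_\ell=\operatorname{tr}Q_\ell$. A *chain* will mean a finite combination of oriented cells with coefficients in $\mathbb Z/n\mathbb Z$. Let $\operatorname{area}(\ell)$ be the least number of plaquettes in the support of a chain with boundary $\ell$. An $R\times T$ rectangle has area $RT$. Wilson's criterion for quark confinement is the *area law*: $\langle W_\ell\rangle$ decays exponentially in $\operatorname{area}(\ell)$.

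The area law is known for small $\beta$ [OS], including a range of 't Hooft couplings independent of $N$ [CNS1, CNS2]. It also follows from the area law for the center of the group [MP1, Fr]. This covers $\mathrm U(N)$ in $d=3$, through the abelian results of [GM, To]. For $\mathrm{SU}(N)$ the center is finite and deconfines at large $\beta$, so the comparison gives nothing there. Cao, Park and Sheffield [CPS] expressed Wilson loop expectations at every $\beta$ as signed sums over surfaces. The first problem on their list concerns the area law, in particular for $\mathrm{SU}(N)$ at large $\beta$ when $d=3,4$. We solve the anisotropic version of this problem.

### 1.2 Sigma models

Condition on all longitudinal edges. The transverse edges joining two neighboring longitudinal planes then form a two-dimensional $G$-valued spin system, or *sigma model*, in an external gauge field. This way of slicing a gauge theory is due to Durhuus and Fröhlich [DF]; see also [Ch]. When $\beta_\parallel$ is large, the external field is nearly flat on any fixed scale, apart from rare defects.

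Polyakov [Po] predicted that non-abelian sigma models in two dimensions are disordered at every temperature. This was recently proved for spins on spheres [OA1, DHY]. We need a form of disorder that holds for every group above and survives curvature, defects and interactions between planes.

### 1.3 Main results

**Theorem 1.1 (Area law).** *Let $d\ge3$ and $\beta>0$. There are $\beta_*<\infty$ and $\varepsilon>0$, depending only on $G,d,\beta$, with the following property. Suppose that*
$$0\le\beta_{\rm m}\le\beta,\qquad \beta_\parallel\ge\beta_*,\qquad 0\le\beta_\perp\le\varepsilon. \tag{1.3}$$
*Then every Gibbs measure satisfies the following.*

1. *For every loop $\ell$,*
$$|\langle W_\ell\rangle|\le C^{|\ell|}e^{-\sigma\operatorname{area}(\ell)},$$
*where $C,\sigma>0$ depend only on $G,d,\beta,\beta_\parallel$.*
2. *If $\ell$ is an $R\times T$ rectangle with a transverse side and $R,T\ge R_0$, then $|\langle W_\ell\rangle|\le e^{-\sigma_0RT}$. Here $R_0,\sigma_0>0$ depend only on $G,d,\beta$.*

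The couplings (1.2) satisfy (1.3) for large $\xi$, which gives the following.

**Corollary 1.2.** *For every $d\ge3$ and every $\beta>0$, the theory with couplings (1.2) obeys the area law whenever $\xi\ge\xi_0(G,d,\beta)$.*

**Remark 1.3.** When $d=3$ there are no transverse plaquettes, so all couplings can be as large as we like. When $d=4$, five of the six coordinate planes carry arbitrarily large couplings. We know of no earlier proof of the area law for $\mathrm{SU}(N)$ that allows arbitrarily large couplings on all planes of a three-dimensional coordinate subspace.

**Remark 1.4.** The mechanism is non-abelian. The theorem fails for a finite abelian group, which has a perimeter law in $d=3$ when all couplings are large. Part 2 also fails for $\mathrm U(1)$. There the limit $\beta_\parallel\to\infty$ gives plane rotators, whose correlations decay like a power at low temperature [FS].

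**Remark 1.5.** The threshold $\xi_0$ depends on $\beta$, and we do not estimate it. We do not prove the isotropic conjecture, a mass gap, or the existence of a continuum limit.

The proof has two parts, which we state informally. The precise versions are Theorems 2.1 and 3.2.

**Theorem 1.6 (Insensitivity to smooth gauge fields).** *Consider the sigma model in a square of side $L$. Apply a compactly supported external field of order one that varies on scale $L$. The partition function changes by a factor $1+o(1)$ as $L\to\infty$, uniformly in the boundary condition.*

**Theorem 1.7 (Surface bound).** *Under (1.3), $|\langle W_\ell\rangle|$ is at most the probability that a coarse-grained copy of $\ell$ is spanned by a surface in a plaquette percolation in which non-longitudinal plaquettes are rare.*

#### 1.3.1 Discussion of earlier work

The regime (1.3) is related to the transverse lattice of Bardeen and Pearson [BP]. For $d=3$, Orland [Or] derived confinement in this regime by physical arguments based on integrability. Shen [Sh] has recently proved a mass gap for anisotropic theories at what he calls semi-strong couplings.

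The closest rigorous methods concern spins on spheres, which include the $\mathrm{SU}(2)$ sigma model as the $O(4)$ model. The paper [OA1] controls a boundary twist by oscillating rotations about non-commuting axes, and then uses ferromagnetic correlation inequalities. Oscillating rotations also appear in our Section 5.4. The manuscript [OA2] uses an iteration for the stiffness, together with orientation variables on coarse cells. Pei [Pe] adapted the latter construction to small perturbations that preserve only the sign symmetry of the spins. Our Sections 3 and 5 are related to these arguments but use none of their results. In particular, we need no correlation inequality.

Spreading out center vortices is an idea of Mack and Petkova [MP2]. The percolation comes from the Edwards–Sokal construction [ES], and its topological interpretation follows [ACCFR, DS]. Section 4 uses a form of Dobrushin's walls and ceilings [Do]. Our surfaces differ from those of [CPS]: they live on a coarse lattice and have positive weights.

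### 1.4 Summary of paper and reading guide

Section 2 defines the sigma model and states the estimate we need for it. Section 3 derives the surface bound, and Section 4 deduces Theorem 1.1. Section 5 proves the sigma model estimate and can be read directly after Section 2. Section 6 lists open problems.

## 2 Notation and background

Distances are in the $\ell^\infty$ norm. Let $\mathfrak h$ be the Lie algebra of $H$, which is semisimple. Fix a bounded measurable right inverse $\operatorname{Log}$ of the exponential map of $G$ that is the usual logarithm near $1$.

Write a positively oriented edge of $\mathbb Z^2$ as $e=(x,\mu)$. It runs from $x$ to $x'=x+e_\mu$. The sigma model has spins $U_x\in G$, a *connection* $A_e\in G$, and arbitrary complex $N\times N$ matrices $M_e$ of operator norm at most $\beta$. Set
$$R_e=A_eU_{x'}M_eU_x^{-1},\qquad \mathcal H_A(U)=\sum_e\operatorname{Re}\operatorname{tr}R_e .$$
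For finite $B\subset\mathbb Z^2$, let $\mathcal Z_B(A)$ be the Haar integral of $e^{\mathcal H_A}$ over the spins in $B$, keeping only the edges that meet $B$. It depends on $M$ and on the spins adjacent to $B$. The substitution $U=gU'$ replaces $A_e$ by $g_x^{-1}A_eg_{x'}$.

Write vertices of $\mathbb Z^d$ as $(x,y)\in\mathbb Z^2\times\mathbb Z^{d-2}$. For a transverse direction $j$, the *sheet* $(y,j)$ consists of the edges from $(x,y)$ to $(x,y+e_j)$, $x\in\mathbb Z^2$. Call their matrices $U_x$, and let $A,A'$ be the longitudinal fields in the planes $y,y+e_j$. The mixed plaquettes of this sheet contribute exactly $\mathcal H_A(U)$ to (1.1), with $M_e=\beta_{\rm m}(A'_e)^{-1}$.

For $a=(a_1,a_2):\mathbb R^2\to\mathfrak h^2$, put $a^L_{(x,\mu)}=L^{-1}a_\mu(x/L)$.

**Theorem 2.1.** *Let $\Omega\subset\mathbb R^2$ be an open square, let $\Omega_0\subset\Omega$ be compact, and let $\beta,K<\infty$. With $B=L\Omega\cap\mathbb Z^2$,*
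$$\lim_{L\to\infty}\ \sup\left|\log\frac{\mathcal Z_B(\exp a^L)}{\mathcal Z_B(1)}\right|=0 .$$
*The supremum is over all $M$, all boundary spins, and all $a$ supported in $\Omega_0$ with $\|a\|_{C^3}\le K$.*

We also use the following domination theorem.

**Theorem 2.2 (Liggett–Schonmann–Stacey [LSS]).** *Given $d$, $m$ and $\eta>0$, there is $q>0$ with the following property. Suppose a random subset of $\mathbb Z^d$ contains each vertex with conditional probability at most $q$, given its restriction to the vertices at distance more than $m$ from that vertex. Then it is stochastically dominated by Bernoulli site percolation of density $\eta$.*

## 3 A surface bound for Wilson loop expectations

Let $L>100$ be odd, and let $v(x)$ be the point of $\mathbb Z^2$ nearest to $x/L$. The map $(x,y)\mapsto(v(x),y)$ sends the original *fine* lattice to a *coarse* copy of $\mathbb Z^d$. It sends edges to edges or vertices, and a loop $\ell$ to a loop $\ell'$ with $|\ell'|\le|\ell|$. Dilate a chain spanning $\ell'$ by $L$ in the longitudinal directions, and join its boundary to $\ell$ edge by edge. This shows that
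$$\operatorname{area}(\ell)\le L^2\operatorname{area}(\ell')+CL^2|\ell|. \tag{3.1}$$

**Definition 3.1.** On the coarse lattice, let $\mathcal V$ contain each vertex with probability $\eta$, and let $\mathcal C$ contain each longitudinal plaquette with probability $p_0$, all independently. Put $\square_v=v+[-2,2]^d$. Given a box $\Lambda$ containing $\ell'$, call a plaquette of $\Lambda$ *usable* if at least one of the following holds:

- it lies in $\square_v$ for some $v\in\mathcal V$;
- it is longitudinal and not in $\mathcal C$;
- it is within distance $7$ of $\ell'\cup\Lambda^c$.

Let $\operatorname{Span}_\Lambda(\ell')$ be the event that $\ell'$ is the boundary of a chain of usable plaquettes.

**Theorem 3.2.** *Given $\beta$ and $\eta\in(0,1)$, there are $L,\beta_*,\varepsilon$ such that under (1.3), for every Gibbs measure, every loop $\ell$ and every box $\Lambda$ containing $\ell'$,*
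$$|\langle W_\ell\rangle|\le\mathbb P(\operatorname{Span}_\Lambda(\ell')).$$
*Here $p_0>0$ depends only on $G,d,\beta,\eta,\beta_\parallel$.*

The proof averages over multiplications by central elements. Let $s$ be a $Z$-valued function on directed coarse edges, with $s(e^{-1})=s(e)^{-1}$. Write $ds(p)$ and $s(\ell')$ for its products around $p$ and $\ell'$. Let $s^*$ be its pullback to fine edges, equal to $1$ on collapsed edges.

Replacing $Q$ by $s^*Q$ multiplies $W_\ell$ by $s(\ell')$. It multiplies $Q_p$ by $ds(p')$ if $p$ maps onto a plaquette $p'$, and otherwise leaves $Q_p$ unchanged. In a given sheet, the values of $ds$ on mixed plaquettes form a $Z$-valued function $t$ on the edges of the coarse $\mathbb Z^2$. The action of the sheet becomes $\mathcal H_{t^*A}$. We first spread out this sharp change.

### 3.1 Smoothing in one sheet

A *face* is a square $v+[0,1]^2$ with $v\in\mathbb Z^2$. The *skeleton* is the union of the sides of all faces. The *dual grid* is the set of points with a coordinate in $\mathbb Z+\frac12$. We say that $t$ is *closed* on a face if its product around the face is $1$.

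**Interpolation.** For $\sigma\in Z^{\mathbb Z^2}$ we construct a smooth map $f_\sigma:\mathbb R^2\to H$. For each $w\in Z$, fix a smooth path $\omega_w:[0,1]\to H$ equal to $1$ on $[0,0.45]$ and to $w$ on $[0.55,1]$. On the strip of half-width $0.42$ around the side from $v$ to $v'=v+e_\mu$, set
$$f_\sigma(u)=\sigma_v\,\omega_{\sigma_v^{-1}\sigma_{v'}}(u_\mu-v_\mu).$$
These definitions agree on overlaps. Keep them at distance at least $0.1$ from the centers of faces, and extend smoothly over the rest. This is possible because $H$ is simply connected.

We choose one extension for each pattern of four corner values, up to a common factor. Then $f_{w\sigma}=wf_\sigma$ for $w\in Z$, and each derivative of $f_\sigma$ is bounded uniformly in $\sigma$. At distance more than $0.1$ from the dual grid, $f_\sigma$ equals the value of $\sigma$ at the nearest vertex.

**Frames.** We next adapt $f_\sigma$ to the connection $A$. For $x\in Lv+[0,L)^2$, let $P_v(x)$ be the product of $A$ along a fixed path from $x$ to $Lv$ in this square. Let $\lambda_{v,\mu}$ be $\operatorname{Log}$ of the product along the segment from $Lv$ to $L(v+e_\mu)$.

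Fix smooth functions $\psi_1,\psi_2$ that equal $1$ within distance $0.21$ of $(1,\frac12)$ and $(\frac12,1)$ respectively, and vanish beyond distance $0.24$. Define
$$c(x)=P_v(x)\exp\Big(\sum_\mu\psi_\mu(x/L-v)\lambda_{v,\mu}\Big),\qquad g_\sigma(x)=c(x)f_\sigma(x/L)c(x)^{-1}.$$

Suppose $x/L$ lies on a side, or inside a face on which $t$ is closed. On that side or face write $t=d\sigma$, meaning $t(v,v')=\sigma_v^{-1}\sigma_{v'}$, and set $h_x=\sigma_{v(x)}^{-1}g_\sigma(x)$. This does not depend on the choice of $\sigma$. Inside the other faces set $h_x=1$.

**Three connections.** Fix a smooth periodic function $\chi$ that is $0$ within distance $0.12$ of the midpoints of sides, and $1$ beyond distance $0.15$ from them. Define
$$A^0_e=A_e,\qquad A^2_e=h_x^{-1}t^*_eA_eh_{x'},\qquad A^1_e=\exp\big(\chi(x/L)\operatorname{Log}(A^2_eA_e^{-1})\big)A_e .$$
Thus $\mathcal H_{t^*A}(hU)=\mathcal H_{A^2}(U)$. Where $t=d\sigma$, we have $A^2_e=g_\sigma(x)^{-1}A_eg_\sigma(x')$.

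A *large block* is the set of $x$ with $x/L$ in a given open face. A *small block* is the set of $x$ with $x/L$ at distance less than $0.2$ from a given midpoint. No edge meets two blocks of the same kind.

The connections $A^2$ and $A^1$ differ only on edges meeting small blocks. The connections $A^1$ and $A^0$ differ only on edges meeting large blocks. Indeed, on an edge along the skeleton either $\chi=0$ or $h_x=h_{x'}=t_e^*=1$.

Define the *ratio* of a large block $B$ to be $\mathcal Z_B(A^1)/\mathcal Z_B(A^0)$, and that of a small block to be $\mathcal Z_B(A^2)/\mathcal Z_B(A^1)$. Attach to $v$ the large block of $v+[0,1]^2$ and the small blocks of its bottom and left sides.

**Lemma 3.3.** *For every $\eta'>0$ there are $L$ and $\delta>0$ with the following property. Suppose $t$ is closed on each face of $v+[-2,2]^2$, and $1-\operatorname{Re}\operatorname{tr}A_p\le\delta$ for every plaquette in $Lv+[-3L,3L]^2$. Then the three ratios attached to $v$ lie in $[e^{-\eta'},e^{\eta'}]$, for all $M$ and all boundary spins.*

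*Proof.* Write $t=d\sigma$ on $v+[-2,2]^2$. First suppose that $A$ is exactly flat in the given square, so that $A_e=r_xr_{x'}^{-1}$. Then $c(x)=r_x\tilde c(x/L)$, where on the half-open face with corner $w$,
$$\tilde c(u)=r_{Lw}^{-1}\exp\Big(\sum_\mu\psi_\mu(u-w)\lambda_{w,\mu}\Big).$$
Since $\exp\lambda_{w,\mu}=r_{Lw}r_{L(w+e_\mu)}^{-1}$, the function $\tilde c$ is constant within distance $0.21$ of each midpoint. Its jumps therefore occur only where $f_\sigma$ is locally a constant scalar. Hence $\tilde g=\tilde cf_\sigma\tilde c^{-1}$ is a smooth $H$-valued function, with derivative bounds independent of $L,A,\sigma$.

It follows that
$$\alpha_\mu(u)=L\operatorname{Log}\big(\tilde g(u)^{-1}\tilde g(u+e_\mu/L)\big)\in\mathfrak h$$
is bounded in $C^3$, uniformly for large $L$. It vanishes beyond distance $0.11$ from the dual grid. The substitution $U=rU'$ turns $A^0,A^1,A^2$ into $1$, $\exp(\chi\alpha)^L$ and $\exp\alpha^L$.

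The form $\chi\alpha$ vanishes within distance $0.12$ of the skeleton, so Theorem 2.1 applies to the large block. In a small block, substitute further $U'=\tilde g^{-1}U''$. This turns $A^2$ into $1$ and $A^1$ into $\exp a^L$, where $a=(\chi-1)\tilde g\alpha\tilde g^{-1}$. On this block $a$ is supported within distance $0.15$ of the midpoint, so Theorem 2.1 applies again. Fix $L$ so that the three logarithms are at most $\eta'/2$ in absolute value.

For this $L$, regard the ratios as functions of $\sigma$, $M$, the boundary spins, the restriction of $A$ to the square, and the logarithms $\lambda_{w,\mu}$. Allow any logarithms that obey the bound on $\operatorname{Log}$. These data range over a compact set. The ratios are continuous near the subset where $A$ is flat, because $A^2_eA_e^{-1}$ is close to $1$ there. Compactness gives $\delta$. ∎

### 3.2 Flatness of the longitudinal planes

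**Lemma 3.4.** *Fix $\beta,L,\delta,\eta'$. Call a coarse vertex $(v,y)$ curved if $1-\operatorname{Re}\operatorname{tr}Q_p>\delta$ for some plaquette in $(Lv+[-3L,3L]^2)\times\{y\}$. If $\beta_{\rm m}\le\beta$ and $\beta_\parallel$ is large enough, then in every Gibbs measure the curved vertices are dominated by Bernoulli percolation of density $\eta'$.*

*Proof.* Take a concentric $m\times m$ square in the same plane, with $m\ge6L$ even. Let $\mathcal E$ be the sum of $1-\operatorname{Re}\operatorname{tr}Q_p$ over its plaquettes. Condition on every edge except its interior edges.

Write the product around its boundary as $e^\lambda$, with $\lambda$ bounded. In coordinates based at a corner, consider $Q_{(x,1)}=1$ and $Q_{(x,2)}=\exp(x_1\lambda/m^2)$. This configuration has the same boundary product, so a gauge transformation of it has the prescribed boundary values. It has $\mathcal E\le C/m^2$, which is at most $\delta/3$ for a suitable $m$.

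By uniform continuity, $\{\mathcal E\le2\delta/3\}$ has Haar measure at least some $c>0$, uniformly in the boundary values. The mixed plaquettes contribute at most $C\beta m^2$ to the action in absolute value. The conditional probability of $\mathcal E>\delta$ is therefore at most
$$c^{-1}\exp(2C\beta m^2-\beta_\parallel\delta/3).$$
This tends to $0$ as $\beta_\parallel\to\infty$. The conditioning determines which vertices at distance more than $m$ from $(v,y)$ are curved. Apply Theorem 2.2. ∎

### 3.3 A change of variables

Let $s$ range over the $Z$-valued functions on the edges of $\Lambda$, extended by $1$. Let $\Delta$ be the set of fine edges whose image is within distance $10$ of $\Lambda$. Condition on $Q$ outside $\Delta$, and keep only the terms of the action that involve $\Delta$.

Introduce reference variables $A$ on longitudinal edges and $U^0$ on transverse edges, equal to $Q$ outside $\Delta$. Introduce also a variable $\zeta_B\in[0,1]$ for each block, in each sheet, within coarse distance $5$ of $\Lambda$. Given $s$, do the following in every sheet.

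1. Construct $t,h,A^1,A^2$ from $s$ and $A$, and construct $M$ from $A$.
2. Obtain $U^1$ from $U^0$ by resampling these large blocks from their conditional laws with connection $A^1$.
3. Obtain $U^2$ from $U^1$ by resampling these small blocks with connection $A^2$.

We realize each resampling as a fixed measurable function of a uniform $\zeta_B$, the boundary spins, and the connection and matrices $M_e$ on the edges meeting $B$. Finally, set
$$Q(s)=s^*A\ \text{ on longitudinal edges},\qquad Q(s)=s^*hU^2\ \text{ on transverse edges}.$$

For a coarse vertex $v=(v_\parallel,y)$, let $w_v(s)$ be the product of two kinds of factors:

- the ratios attached to $v_\parallel$ in the sheets $(y,j)$, evaluated at $U^0$ for large blocks and at $U^1$ for small blocks;
- the factors $\exp(\beta_\perp\operatorname{Re}\operatorname{tr}Q_p(s))$ for transverse plaquettes whose lowest corner is in $(Lv_\parallel+[0,L)^2)\times\{y\}$.

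By construction, $w_v$ depends on $s$ only through $ds$ in $\square_v$. Similarly,
$$W_\ell(Q(s))=s(\ell')\,F(s), \tag{3.2}$$
where $|F|\le1$ and $F$ depends on $s$ only through $ds$ within distance $4$ of $\ell'$.

**Lemma 3.5.** *For each $s$, the image under $Q(s)$ of the measure*
$$\exp\Big(\sum_{\rm sheets}\mathcal H_A(U^0)+\beta_\parallel\sum_{p\ \rm longitudinal}\operatorname{Re}\operatorname{tr}(s^*A)_p\Big)\prod_vw_v(s)\;dA\,dU^0\,d\zeta \tag{3.3}$$
*is the unnormalized Gibbs measure on $\Delta$.*

*Proof.* Fix $A$ and a sheet. Given the spins outside the large blocks, these blocks are independent. Multiplying $e^{\mathcal H_{A^0}(U^0)}dU^0$ by their ratios and resampling them therefore gives $e^{\mathcal H_{A^1}(U^1)}dU^1$. In the same way, the small blocks turn this measure into $e^{\mathcal H_{A^2}(U^2)}dU^2$.

The exponent $\mathcal H_{A^2}(U^2)$ is the mixed action of $Q(s)$ in the sheet. The remaining factors of (3.3) give the longitudinal and transverse actions of $Q(s)$. Finally, $(A,U^2)\mapsto Q(s)$ preserves Haar measure, because $h$ depends only on $s$ and $A$. ∎

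### 3.4 Proof of Theorem 3.2

Call $v$ *good* if $A$ satisfies the flatness hypothesis of Lemma 3.3 around $v_\parallel$ in the plane $y$. Call $v$ *regular* if it is good and $ds=1$ on all longitudinal plaquettes of $\square_v$.

The product of $ds$ over the boundary of a three-dimensional cube is $1$. So at a regular vertex, $t$ is closed on the faces required by Lemma 3.3. Choose $L$ and $\delta$, and then $\varepsilon\le1$, so that
$$|\log w_v(s)|\le\eta/4\quad\text{whenever $v$ is regular}.$$
In all cases $|\log w_v|\le K_0:=C(1+\beta)L^2$.

Now make $s$ random. Give it probability proportional to $\theta^{k(s)}$, where $\theta>0$ is small and $k(s)$ counts the longitudinal plaquettes of $\Lambda$ with $ds\ne1$. In each plane of $\Lambda$, the map from $s$ to its plaquette values is a surjective homomorphism. These values are therefore independent, and each differs from $1$ with probability at most $n\theta$.

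Given $s$, sample the reference variables from (3.3), normalized. Average also over the exterior of $\Delta$. By Lemma 3.5, $Q=Q(s)$ has the given Gibbs law and is independent of $s$.

Put
$$\tilde w_v(s)=w_v(s)\exp\big(K_0\,\#\{p\subset\square_v\text{ longitudinal}:ds(p)\ne1\}\big).$$
If $v$ is good, then $\tilde w_v(s)\ge e^{-\eta/4}$ for every $s$. If $v$ is regular, then also $\tilde w_v(s)\le e^{\eta/4}$. Given the reference variables, the law of $s$ is proportional to
$$\prod_v\tilde w_v(s)\prod_{p\ \rm longitudinal}u_p(ds(p)). \tag{3.4}$$
Here $u_p$ collects the longitudinal action, the factor $\theta$, and the compensation for the exponentials in $\tilde w$. Only finitely many factors depend on $s$. We have $\min u_p/\max u_p\ge p_0$ for some $p_0>0$ with the dependence stated in the theorem.

**Opening and closing factors.** Given all the variables so far, make the following choices using independent uniform variables. Close each good vertex $v$ with probability $e^{-\eta/4}/\tilde w_v(s)$. Close each longitudinal plaquette with probability $\min u_p/u_p(ds(p))$. All other vertices and longitudinal plaquettes are *open*.

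Condition on these choices and on the reference variables. In (3.4), every closed factor is replaced by a constant, and every open factor has a constant subtracted from it. Thus the conditional weight of $s$ depends only on $ds$ on the open plaquettes and in the cubes $\square_v$ of open vertices. Let $\mathcal O$ consist of these plaquettes of $\Lambda$, together with the plaquettes of $\Lambda$ within distance $7$ of $\ell'\cup\Lambda^c$.

**Cancellation.** Suppose $\ell'$ bounds no chain in $\mathcal O$. Characters separate the points of a finite abelian group, so there is $s_0$ on the edges of $\Lambda$ with $ds_0=1$ on $\mathcal O$ and $s_0(\ell')\ne1$.

Since $d\ge3$, the boundary of $\Lambda$ is simply connected, and its plaquettes lie in $\mathcal O$. After a $Z$-valued gauge transformation we may therefore assume that $s_0=1$ on this boundary. Then $ds_0=1$ outside $\Lambda$ as well.

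Multiplication by $s_0$ preserves the conditional law of $s$. By (3.2), it multiplies $W_\ell$ by $s_0(\ell')\neq1$. The conditional expectation of $W_\ell$ is therefore zero, and
$$|\langle W_\ell\rangle|\le\mathbb P(\ell'\text{ bounds a chain in }\mathcal O).$$

**Domination.** Let $v$ be an open vertex at distance more than $3$ from $\Lambda^c$. Then at least one of the following occurs:

1. $ds\ne1$ on a longitudinal plaquette of $\Lambda$ in $v+[-3,3]^d$;
2. $v$ is curved for $Q$;
3. the uniform variable of $v$ exceeds $e^{-\eta/2}$.

Indeed, if the first two fail, then $A_p=Q_p$ in the relevant square and $v$ is regular.

By Theorem 2.2, the first set of vertices is dominated by Bernoulli percolation of density $\eta/4$ when $\theta$ is small. By Lemma 3.4, so is the second when $\beta_*$ is large. The third is Bernoulli with density at most $\eta/2$. The three sets are independent of each other and of the uniform variables of the plaquettes. A plaquette is closed whenever its uniform variable is below $p_0$. We can thus couple everything so that all plaquettes of $\mathcal O$ are usable. ∎

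## 4 The area law

Longitudinal plaquettes are usable with probability close to one, so counting surfaces directly does not suffice. We use the fact that a surface can leave a longitudinal plane only through the rare cubes. In the next proof, constants $C$ depend only on $d$.

**Proposition 4.1.** *There is $\eta=\eta(d)>0$ such that, for every $p_0>0$, there are $C',c'>0$ with*
$$\mathbb P(\operatorname{Span}_\Lambda(\ell'))\le (C')^{|\ell'|}e^{-c'\operatorname{area}(\ell')}$$
*for every loop $\ell'$, provided $\Lambda^c$ is far enough from $\ell'$.*

*Proof.* Join two vertices of $\mathcal V$ if their cubes intersect, and call the components *clusters*. At most $C^k$ connected sets of $k$ vertices contain a given vertex. So for small $\eta$ all clusters are finite.

Let $D$ be a large integer. Call a cluster $K$ *small* if $|K|\le D$ and *large* otherwise. Let $\operatorname{box}(K)$ be the smallest box containing its cubes. It has diameter at most $4|K|$.

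A *hole* is a plaquette of $\mathcal C$ that lies in the box of no small cluster. A given longitudinal plaquette is a hole with probability at least
$$p_0\Big(1-\sum_{k\ge1}(8k+1)^d(C\eta)^k\Big)\ge p_0/2 .$$
This event depends only on variables within distance $8D$.

Divide each longitudinal plane into closed squares of side $D^d$, called *tiles*. They are indexed by $\mathbb Z^d$, and we call two tiles adjacent if their indices are at distance $1$. Call a tile *remote* if its distance from $\ell'\cup\Lambda^c$ exceeds $20D$.

*Step 1: removing small clusters.* Let $\Sigma$ be a usable chain with $\partial\Sigma=\ell'$. Consider a small cluster $K$ whose box is at distance more than $10$ from $\ell'\cup\Lambda^c$. Let $\Sigma_K$ be the restriction of $\Sigma$ to the non-longitudinal plaquettes in the cubes of $K$.

If a transverse edge lies in one of these cubes, every plaquette of $\Sigma$ containing it belongs to $\Sigma_K$. Hence $\partial\Sigma_K$ has no transverse edge, and is a sum of cycles in longitudinal planes. Fill each cycle within its plane. This completes $\Sigma_K$ to a chain $\hat\Sigma_K$ in $\operatorname{box}(K)$ with zero boundary. Put $\Sigma'=\Sigma-\sum_K\hat\Sigma_K$, so that $\partial\Sigma'=\ell'$.

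We claim that *a remote tile meeting the support of $\Sigma'$ either meets a cube of a large cluster or contains no hole.* Suppose it meets no such cube. Then no non-longitudinal plaquette of $\Sigma'$ touches it. Since $\partial\Sigma'$ vanishes nearby, all longitudinal plaquettes touching the tile have the same coefficient in $\Sigma'$. At a hole of the tile, $\Sigma$ and every $\hat\Sigma_K$ vanish. A hole would thus make this common coefficient zero, which proves the claim.

*Step 2: both kinds of tiles are rare.* Fix $i$ tiles. They contain at least $iD^d/C$ plaquettes at mutual distances greater than $20D$. The probability that none of these tiles contains a hole is at most
$$(1-p_0/2)^{iD^d/C}\le\eta^i,$$
provided $D$ is large in terms of $p_0$.

Suppose instead that each of the $i$ tiles meets a cube of a large cluster. A cube meets at most $C_0=C_0(d)$ tiles. So the clusters involved are disjoint connected sets of total size at least $i/C_0$. A union bound over such families gives probability at most
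$$\eta^{i/(2C_0)}\exp\Big(\sum_K\eta^{|K|/2}\Big)\le\eta^{i/(2C_0)}\exp\Big(CiD^{2d}\sum_{k>D}(C\sqrt\eta)^k\Big)\le q^i .$$
Here $K$ runs over connected sets of more than $D$ vertices with a cube meeting one of the tiles, and $q=e\eta^{1/(2C_0)}$. The last inequality holds when $C\sqrt\eta\le1/2$ and $D$ is large. Note that $\eta\le q$.

*Step 3: counting.* Discard the edge-connected components of the support of $\Sigma'$ that contain no edge of $\ell'$. They have zero boundary, so at least $\operatorname{area}(\ell')$ plaquettes remain. The tiles meeting these plaquettes or $\ell'$ form a connected set of at least
$$k=\big\lceil\operatorname{area}(\ell')/(CD^{2d})\big\rceil$$
tiles. We may assume $k\ge1$. Choose a connected subset of exactly $k$ tiles containing a fixed tile that meets $\ell'$. There are at most $C^k$ possibilities.

If $\Lambda^c$ is far enough away, at most $k_0=CD^d|\ell'|$ of these tiles fail to be remote. So at least $(k-k_0)/2$ of them are of the same one of the two kinds in Step 1. By Step 2,
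$$\mathbb P(\operatorname{Span}_\Lambda(\ell'))\le2(2C)^kq^{(k-k_0)/2}.$$
Choose $\eta$, depending only on $d$, so that $2C\sqrt q\le e^{-1}$. Then choose $D$. ∎

*Proof of Theorem 1.1.* Apply Theorem 3.2 with a small $\eta=\eta(d)$. Part 1 follows from Proposition 4.1 and (3.1).

For part 2, let the sides of length $T$ be transverse, and measure height along them from $0$ to $T$. The loop $\ell'$ is an $R'\times T$ rectangle with $R'\ge R/L-1$. Take $\Lambda^c$ far away, and let $\Sigma$ be a usable chain spanning $\ell'$.

For $20\le i\le T-20$, the plaquettes of $\Sigma$ running from height $i$ to height $i+1$ project to a $1$-chain in $\mathbb Z^{d-1}$. Its boundary consists of two points at distance $R'$, so its support contains a path between them. Consider a part of this path that crosses the annulus of radii $10$ and $R'-10$ around the first point. Its plaquettes are not longitudinal, so they lie in cubes $\square_v$ with $v\in\mathcal V$.

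Thus $\mathcal V$ contains a connected set of at least $R'/4-5$ vertices, at heights within $2$ of $i$, that comes within distance $13$ of a fixed point. This has probability at most $C(C\eta)^{R'/4-5}\le e^{-R'}$ for small $\eta$ and large $R'$. The events for every tenth value of $i$ are independent. Multiplying their bounds proves part 2, with constants that do not involve $p_0$. ∎

## 5 The sigma model in a smooth gauge field

We now prove Theorem 2.1. The derivative of $\log\mathcal Z_B$ with respect to the connection is the mean of a current. We first show that a quadratic form, the stiffness, can be made small by adding local divergences to this current. We then show that the stiffness controls the mean current.

Constants $C$ depend only on $G$ and $\beta$, and in Section 5.4 also on $\Omega,\Omega_0,K$. They never depend on the cutoffs introduced below. Terms written $O_\varphi(\cdot)$ or $o(1)$ may depend on them.

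### 5.1 Integration by parts

For $E\in\mathfrak h$ and finitely supported $\mathfrak h$-valued edge functions $b,c$, define
$$J_e(E)=\operatorname{Re}\operatorname{tr}(ER_e),\qquad J(b)=\sum_eJ_e(b_e),\qquad S(b,c)=\sum_e\operatorname{Re}\operatorname{tr}(b_ec_eR_e).$$
Let $f:\mathbb Z^2\to\mathfrak h$ be finitely supported among the integrated sites. Let $X_f$ be the derivative at $t=0$ along $U_x\mapsto e^{tf_x}U_x$. Put $(Df)_e=A_ef_{x'}A_e^{-1}-f_x$ and $[b,f]_e=[b_e,f_x]$. Since $X_fR_e=(Df)_eR_e+[f_x,R_e]$,
$$X_f\mathcal H=J(Df),\qquad X_fJ(b)=S(b,Df)+J([b,f]). \tag{5.1}$$

For a smooth local function $F$, let $\operatorname{div}(F,f)=X_fF+F\,J(Df)$. Invariance of Haar measure gives
$$\mathbb E[\operatorname{div}(F,f)F']=-\mathbb E[F\,X_fF']. \tag{5.2}$$
Taking $F=J(b)$ and $F'=1$ gives the Ward identity
$$\mathbb E[J(b)J(Df)]+\mathbb E S(b,Df)=-\mathbb E J([b,f]). \tag{5.3}$$
If $X_f$ and $X_{f'}$ commute, two applications of (5.2) give
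$$\mathbb E[\operatorname{div}(F,f)\operatorname{div}(F',f')]=\mathbb E[(X_{f'}F)(X_fF')]-\mathbb E[FF'\,X_fX_{f'}\mathcal H]. \tag{5.4}$$

A *triple* consists of nonzero $T,E,E'\in\mathfrak h$ with
$$[T,E]=E',\qquad[E,E']=T,\qquad[E',T]=E.$$
The $\mathfrak{su}(2)$ subalgebras attached to the roots span $\mathfrak h$. We can therefore fix a basis of $\mathfrak h$ in which each element is the member $E$ of a fixed triple.

### 5.2 Currents in stationary states

A *stationary state* is a translation-invariant law of $(M,U)$ on $\mathbb Z^2$ under which, given $M$, the spins form a Gibbs measure with $A=1$. In this subsection and the next we work in such a state.

For real $\psi$ on $\mathbb Z^2$, write $d\psi(x,\mu)=\nabla_\mu\psi(x)=\psi(x')-\psi(x)$, and let $\|d\psi\|$ be the $\ell^2$ norm. Fix a triple and put
$$j_e=J_e(E)+iJ_e(E'),\qquad j(d\psi)=\sum_ed\psi(e)\,j_e .$$
By (5.1),
$$X_{\psi T}j_e=i\psi(x)j_e+s_e\,d\psi(e),\qquad X_{\psi T}X_{\psi'T}\mathcal H=\sum_eh_e\,d\psi(e)\,d\psi'(e), \tag{5.5}$$
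where $s_e,h_e$ are fixed functions of $R_e$, bounded by $C$.

Write $\hat u(k)=\sum_xu(x)e^{ik\cdot x}$, and let $dk$ be normalized Lebesgue measure on $[-\pi,\pi]^2$. For frequencies, $|k|$ is the Euclidean norm. Let $\rho$ be the positive semidefinite $2\times2$ matrix-valued measure with
$$\mathbb E[j_{x,\mu}\bar j_{0,\nu}]=\int e^{ik\cdot x}\rho_{\mu\nu}(dk).$$
We write $\operatorname{Tr}$ for the trace of a $2\times2$ matrix.

**Lemma 5.1.** *In every stationary state, $\operatorname{Tr}\rho(\{|k|\le t\})\le Ct^2$ for all $t>0$. In particular, $\mathbb EJ_e=0$.*

*Proof.* Let $Y$ be a member of the triple, and let $\Theta_\psi$ be the map $U_x\mapsto e^{\psi(x)Y}U_x$. Then
$$\mathcal H\circ\Theta_\psi-\mathcal H=J(Yd\psi)+O(\|d\psi\|^2),\qquad \mathbb E[F\circ\Theta_\psi]=\mathbb E\big[Fe^{\mathcal H\circ\Theta_{-\psi}-\mathcal H}\big].$$
Taking $F=1$ gives $\mathbb Ee^{J(Yd\psi)}\le e^{C\|d\psi\|^2}$ for every finitely supported $\psi$. This has two consequences. First, $\|j(d\theta)\|_{L^4}\le C\|d\theta\|$ for finitely supported $\theta$. Second, by Cauchy–Schwarz, $\|F\circ\Theta_\psi\|_{L^2}\le e^{C\|d\psi\|^2}\|F\|_{L^4}$.

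Take $Y=T$. Then $j_e\circ\Theta_\psi=e^{i\psi(x)}j_e+O(|d\psi(e)|)$. Hence, when $\|d\psi\|\le C$,
$$\Big\|\sum_ed\theta(e)e^{\pm i\psi(x)}j_e\Big\|_{L^2}\le C\|d\theta\|.$$

Let $r\ge1$. Choose such a $\psi$ with values in $[0,1]$, equal to $1$ on $[-r,r]^2$ and to $0$ off $[-2r,2r]^2$. Choose $\theta$ equal to $x_\mu$ on $[-3r,3r]^2$, with $\|d\theta\|\le Cr$. Subtracting the two sums gives
$$\mathbb E\Big|\sum_x\sin\psi(x)\,j_{x,\mu}\Big|^2\le Cr^2 .$$
The Fourier transform of $\sin\psi$ has real part at least $r^2/C$ when $|k|\le1/(4r)$. This proves the bound for $t\le1/4$, and it is trivial otherwise. A nonzero mean of $j_e$ would give $\rho$ an atom at $0$. Applying this to each basis element proves the last claim. ∎

A *bump of scale $r\ge1$ and size $K'$* is a function $u(x)=v(x/r)$, with $v$ supported in the unit ball and $\|v\|_{C^4}\le K'$. Summation by parts, followed by Lemma 5.1 on dyadic annuli, gives
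$$|\hat u(k)|\le CK'r^2(1+r|k|)^{-4},\qquad\int|\hat u|\,\big(\operatorname{Tr}\rho(dk)+dk\big)\le CK'. \tag{5.6}$$

### 5.3 Vanishing of the stiffness

Since mean currents vanish, (5.3) gives $\mathbb E[j(d\theta)\bar j_{0,\mu}]=\kappa_\mu\nabla_\mu\theta(0)$, where
$$\kappa_\mu=-\mathbb E\operatorname{Re}\operatorname{tr}\big((E^2+E'^2)R_{0,\mu}\big).$$
Put $\kappa=\operatorname{diag}(\kappa_1,\kappa_2)$ and $\mathbf d(k)=(e^{-ik_\mu}-1)_{\mu=1,2}$. In Fourier variables the identity reads $\mathbf d^{\mathsf T}\rho=\mathbf d^{\mathsf T}\kappa\,dk$.

A *cutoff* is an even, finitely supported function $\varphi:\mathbb Z^2\to\mathbb R$. Put $\varphi_x=\varphi(\cdot-x)$ and define the corrected current
$$\tilde j_{x,\mu}=j_{x,\mu}+\operatorname{div}(ij_{x,\mu},\varphi_xT).$$
By (5.2), $\tilde j$ and $j$ have the same correlations beyond a distance determined by $\varphi$. So the spectral measure of $\tilde j$ is $\tilde\rho=\rho+P(k)\,dk$, where $P$ is a trigonometric polynomial. Its degree and coefficients are bounded in terms of $\varphi$, uniformly in the state. We have
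$$\mathbf d^{\mathsf T}\tilde\rho\,\bar{\mathbf d}=\mathbf d^{\mathsf T}(\kappa+P)\bar{\mathbf d}\,dk. \tag{5.7}$$

Define the *stiffness* $\tau(\varphi)=\operatorname{Tr}(\kappa+P(0))$. Fix a smooth radial function $\theta$ supported in the unit ball, with $\int\partial_\mu\theta\,\partial_\nu\theta=\delta_{\mu\nu}$. Put $\theta_L=\theta(\cdot/L)$. By (5.7),
$$\lim_{L\to\infty}\mathbb E|\tilde j(d\theta_L)|^2=\tau(\varphi). \tag{5.8}$$
In particular, $\tau(\varphi)\ge0$.

**Lemma 5.2.** *For every $\eta>0$ there is a cutoff with $\tau(\varphi)\le\eta$ in every stationary state.*

*Proof.* We show that any bound on the stiffness can be nearly halved. Put $\Gamma(u)=\int\hat u\operatorname{Tr}\rho(dk)$. Fix a smooth radial positive definite function $g$ supported in the unit ball, with $g(0)=1$. Put $g_r=g(\cdot/r)$.

*Step 1.* For any fixed cutoff $\varphi'$, uniformly in the state,
$$\operatorname{Tr}\kappa-\Gamma(g_r)\le\tfrac12\tau(\varphi')+O_{\varphi'}(1/r). \tag{5.9}$$
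To see this, form $\tilde\rho$ and $P$ using $\varphi'$. Positivity of $\tilde\rho$ and (5.7) give
$$\operatorname{Tr}\tilde\rho\ \ge\ \frac{\mathbf d^{\mathsf T}(\kappa+P)\bar{\mathbf d}}{|\mathbf d|^2}\,dk=\Big(\frac{k^{\mathsf T}(\kappa+P(0))k}{|k|^2}+O_{\varphi'}(|k|)\Big)dk .$$
The measure $\hat g_r\,dk$ is a probability measure with the symmetries of the square. Under it, $k_\mu k_\nu/|k|^2$ has mean $\delta_{\mu\nu}/2$, and $|k|$ has mean $O(1/r)$. Integrating the inequality against $\hat g_r$ gives
$$\Gamma(g_r)+\operatorname{Tr}P(0)\ge\tfrac12\tau(\varphi')-O_{\varphi'}(1/r).$$
Since $\operatorname{Tr}P(0)=\tau(\varphi')-\operatorname{Tr}\kappa$, this is (5.9).

*Step 2.* Take a logarithmic cutoff of Mermin–Wagner type:
$$\varphi=\frac1m\sum_{a=1}^mg_{r_a},\qquad r_a=2^ar,\qquad w=2\varphi-\varphi^2 .$$
We claim that, uniformly in $r\ge1$ and in the state,
$$\tau(\varphi)=\operatorname{Tr}\kappa-\Gamma(w)+O(m^{-1/2}). \tag{5.10}$$

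Each of $u=\varphi$ and $u=w$ is $1/m$ times a sum of bumps of size $C$, one at each scale $r_a$. By (5.6), $|k|^2|\hat u(k)|\le C/m$ and $\int|\hat u|(\operatorname{Tr}\rho(dk)+dk)\le C$. Therefore
$$\|du\|^2+\mathbb E\Big|\sum_x(\nabla_\nu u)(-x)\,j_{x,\mu}\Big|^2\le\frac Cm\qquad(u=\varphi,w). \tag{5.11}$$

Fix $\mu$ and drop it from the notation for $j$ and $s$. Write $X_x=X_{\varphi_xT}$. These derivatives commute, so (5.2) and (5.4) give
$$\mathbb E[\tilde j_x\bar{\tilde j}_0]=\mathbb E\big[(j_x+iX_0j_x)\overline{(j_0+iX_xj_0)}\big]-\mathbb E[j_x\bar j_0\,X_xX_0\mathcal H].$$
By (5.5),
$$j_x+iX_0j_x=(1-\varphi(x))j_x+is_x(\nabla_\mu\varphi)(x),$$
$$j_0+iX_xj_0=(1-\varphi(x))j_0+is_0(\nabla_\mu\varphi)(-x).$$
Subtract $\mathbb E[j_x\bar j_0]$ and sum over $x$ and $\mu$ to obtain $\operatorname{Tr}P(0)$. There are four contributions.

- The terms with two factors $j$ give $-\Gamma(w)$.
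- The terms with two factors $s$ are bounded by $C\|d\varphi\|^2\le C/m$.
- By stationarity, each cross term is bounded by $C\|\sum_xu(-x)j_x\|_{L^2}$, where $u=(1-\varphi)\nabla_\mu\varphi=\frac12\nabla_\mu w+\frac12(\nabla_\mu\varphi)^2$. By (5.11) this is $O(m^{-1/2})$.
- By (5.5) and stationarity, the term with $X_xX_0\mathcal H$ sums to $-\sum_\nu\mathbb E\big[h_{0,\nu}|\sum_x(\nabla_\nu\varphi)(-x)j_x|^2\big]$. By (5.11) this is $O(1/m)$.

This proves (5.10).

*Step 3.* For $a\le b$, the function $g_{r_a}g_{r_b}-g_{r_a}$ is a bump of scale $r_a$ and size $C2^{a-b}$. There are $2(m-a)+1$ ordered pairs of indices with minimum $a$. So (5.6) gives
$$\Gamma(w)=\sum_{a=1}^m\frac{2a-1}{m^2}\,\Gamma(g_{r_a})+O(1/m).$$
The coefficients are positive and sum to $1$. Combining this with (5.9) and (5.10),
$$\tau(\varphi)\le\tfrac12\tau(\varphi')+O(m^{-1/2})+O_{\varphi'}(1/r).$$
Let $\tau_*$ be the infimum over cutoffs of the supremum of $\tau$ over stationary states. It is finite and nonnegative. The last inequality gives $\tau_*\le\tau_*/2$, so $\tau_*=0$. ∎

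Now choose a cutoff for each basis element $E$, and use its triple to define
$$\tilde J_{x,\mu}(E)=J_{x,\mu}(E)-\operatorname{div}\big(J_{x,\mu}(E'),\varphi_xT\big).$$
Extend linearly to $\mathfrak h$, and put $\tilde J(b)=\sum_e\tilde J_e(b_e)$. This definition makes sense for every connection. For $A=1$ we have $\tilde J_e(E)=\operatorname{Re}\tilde j_e$.

By (5.2), $\tilde J$ and $J$ have the same correlations beyond some distance $r_0$. Define a random bilinear form on $\mathfrak h^2$ by
$$\mathsf n_x(b,c)=-\sum_\mu\operatorname{Re}\operatorname{tr}(b_\mu c_\mu R_{x,\mu})+\sum_{|u|\le r_0}\sum_{\mu,\nu}\Big(\tilde J_{x,\mu}(b_\mu)\tilde J_{x+u,\nu}(c_\nu)-J_{x,\mu}(b_\mu)J_{x+u,\nu}(c_\nu)\Big).$$
It is a continuous local function of $(U,M,A)$.

Call an edge function *slowly varying* if it is supported on $O(L^2)$ edges, has size $O(1/L)$, and changes by $O(1/L^2)$ under unit translations. Let $b,c$ be slowly varying, with supports far from any fixed spins. Replacing $c_{x+u}$ by $c_x$ in the terms with $|u|\le r_0$ gives, for any connection,
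$$\mathbb E[\tilde J(b)\tilde J(c)]=\mathbb E[J(b)J(c)]+\mathbb ES(b,c)+\sum_x\mathbb E\,\mathsf n_x(b_x,c_x)+O_\varphi(1/L). \tag{5.12}$$
If $c=Df$, then (5.3) turns this into
$$\mathbb E[\tilde J(b)\tilde J(Df)]=-\mathbb EJ([b,f])+\sum_x\mathbb E\,\mathsf n_x(b_x,(Df)_x)+O_\varphi(1/L). \tag{5.13}$$

**Proposition 5.3.** *For every $\eta>0$, the cutoffs can be chosen so that $\mathcal N=\mathbb E\,\mathsf n_0$ has norm at most $\eta$ in every stationary state.*

*Proof.* By Lemma 5.2, choose the cutoffs so that every stiffness is at most $\eta'$. Fix a basis element $E$, a direction $\mu$ and a unit vector $c\in\mathfrak h^2$. Take $f=\theta_LE$ and $b_x=\nabla_\mu\theta_L(x)\,c$. Mean currents vanish, so (5.13) gives
$$\lim_{L\to\infty}\mathbb E[\tilde J(b)\tilde J(Df)]=\mathcal N(c,e_\mu\otimes E).$$
By (5.8), $\limsup\mathbb E\tilde J(Df)^2\le\eta'$. The function $L\nabla_\mu\theta_L$ is a bump of scale $2L$ and size $C$, so $\mathbb EJ(b)^2\le C$ by (5.6). Then (5.12) gives $\limsup\mathbb E\tilde J(b)^2\le C+\|\mathcal N\|$.

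Cauchy–Schwarz now yields $\|\mathcal N\|^2\le C\eta'(C+\|\mathcal N\|)$. Take $\eta'$ small. ∎

### 5.4 Proof of Theorem 2.1

Let $\mathbb E$ now refer to the model in $B=L\Omega\cap\mathbb Z^2$ with connection $A=\exp a^L$. All estimates are uniform over the data in the theorem. Fix $\eta>0$ and cutoffs as in Proposition 5.3.

**Local averages.** Fix a smooth function $\psi$ with compact support $\Omega_1\subset\Omega$, equal to $1$ on $\Omega_0$. Consider a square of side $\lfloor\sqrt L\rfloor$ that meets $L\Omega_1$, and average the translates of the law of $(M,U)$ over this square.

Every subsequential limit of such averages is a stationary state. Indeed, the limit is translation invariant, the distance to the fixed spins diverges, $A\to1$ uniformly, and the finite-volume conditional laws are continuous in all their data. By compactness, the average of $\mathbb E\,\mathsf n_x$ over any such square has norm at most $\eta+o(1)$. By Lemma 5.1, the average of $\mathbb EJ_{x,\mu}$ is $o(1)$.

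Cover $L\Omega_1$ by disjoint squares of this kind. For slowly varying $b$ supported within distance $1$ of $L\Omega_1$, we obtain
$$\Big|\sum_x\mathbb E\,\mathsf n_x(b_x,b_x)\Big|\le C\eta\,(L\|b\|_\infty)^2+o(1),\qquad L^{-1}\mathbb EJ(b)=o(1). \tag{5.14}$$

**Oscillating test functions.** Let $\mathfrak m_L$ be the supremum of $|\mathbb EJ(b^L)|$ over all the data and over all $b$ supported in $\Omega_0$ with $\|b\|_{C^3}\le1$. It is finite for each $L$. We show that it tends to zero.

First consider $b=\phi E\,du_\mu$, where $E$ is a basis element and $\phi$ is supported in $\Omega_0$ with $\|\phi\|_{C^3}\le1$. Put $p=\phi E'$ and $q=\psi T$, so that $[p,q]=\phi E$. For a fixed real $\lambda$ with $|\lambda|\ge1$, define
$$f_1=p\cos(\lambda u_\mu)+q\sin(\lambda u_\mu),\qquad f_2=-p\sin(\lambda u_\mu)+q\cos(\lambda u_\mu).$$
Write $\nabla^af=df+[a,f]$ for the continuum covariant derivative. Since $[f_1,f_2]=[p,q]$, expanding gives
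$$\sum_{i=1}^2[\nabla^af_i,f_i]=b'-2\lambda b,\qquad b'=\phi^2[[a,E'],E']+\psi^2[[a,T],T]. \tag{5.15}$$
The form $b'$ is supported in $\Omega_0$, has $C^3$ norm at most $C$, and does not depend on $\lambda$.

Evaluate $f_i$ at the points $x/L$. Taylor's formula gives
$$Df_i=(\nabla^af_i)^L+L^{-1}r_i,$$
where $r_i$ is slowly varying, with bounds depending on $\lambda$. So $Df_i$ is slowly varying and $L\|Df_i\|_\infty\le C|\lambda|+o(1)$. By (5.14), the remainder contributes $o(1)$ to $\mathbb EJ([Df_i,f_i])$. Combining (5.13), (5.14) and (5.15),
$$0\le\sum_{i=1}^2\mathbb E\,\tilde J(Df_i)^2\le2\lambda\,\mathbb EJ(b^L)+C\mathfrak m_L+C\eta\lambda^2+o(1).$$

Use this for both signs of $\lambda$. Then decompose a general $b$ into its finitely many components. The result is
$$\mathfrak m_L\le\frac{C_1}{|\lambda|}\,\mathfrak m_L+C_1\eta|\lambda|+o(1),$$
where $C_1\ge1$ is independent of $\eta$ and $\lambda$. Choosing $|\lambda|=2C_1$ gives $\limsup\mathfrak m_L\le4C_1^2\eta$. Since $\eta$ was arbitrary, $\mathfrak m_L\to0$.

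Finally, for $0\le t\le1$, the derivative of $\log\mathcal Z_B(\exp ta^L)$ in $t$ is the expectation of $J(a^L)$ with connection $\exp ta^L$. It is at most $K\mathfrak m_L$ in absolute value. Integrating over $t$ proves the theorem. ∎

## 6 Open problems

1. Does the area law persist as $\xi$ decreases to $1$ when $d=3,4$? This is the isotropic problem of [CPS]. Our argument treats all $d\ge3$ alike, whereas the isotropic theory is expected to deconfine for $d\ge5$. A solution should therefore need input specific to the dimension.

2. Is there a mass gap under (1.3)? The cancellation in Section 3.4 concerns observables that are charged under the center. It does not control correlations between distant plaquettes.

3. What is the smallest admissible $\xi_0$? The physical picture suggests a comparison with the correlation length of the sigma model. Estimates uniform on that scale could give a confining theory on $\mathbb R^2\times\mathbb Z^{d-2}$.

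4. Can the surfaces of Section 3 be obtained by grouping terms in the signed surface sum of [CPS]?
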